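\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{thmx}{Theorem}
\newtheorem{corx}[thmx]{Corollary}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}

\title[Monotonicity of $\ell^2$-torsion]{Monotonicity of $\ell^2$-torsion for free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $\ell^2$-torsion volume $-\rho^{(2)}$ cannot increase under an epimorphism of free-by-cyclic groups which respects a fibration. This includes every epimorphism preserving the first Betti number. It follows that if the group of a fibred knot $K$ surjects onto the group of a knot $K'$, then the simplicial volume of $K'$ is at most that of $K$. No assumption is made on the degree or the peripheral structure. For hyperbolic knots, equality holds only for isomorphisms.
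\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact orientable aspherical $3$-manifold with empty or toroidal boundary, and let $\Vol(M)$ be the total volume of its hyperbolic pieces. This number can be recovered from the simplicial volume $\|M\|$, by work of Gromov \cite{Gro82}, Soma \cite{Som81} and Thurston \cite{Thu78}. It can also be recovered from the $\ell^2$-torsion $\rho^{(2)}$, by work of L\"uck--Schick \cite{LS99}. Precisely,
\begin{equation}\label{eq volumes}
\Vol(M)=v_3\|M\|=-6\pi\,\rho^{(2)}(\pi_1M),
\end{equation}
where $v_3$ is the volume of the regular ideal tetrahedron.

The first description explains a basic property of volume: it cannot increase under a map of non-zero degree. An epimorphism of fundamental groups may have degree zero, or may ignore the peripheral structure, and then the fundamental class gives no information. Knot groups admit many such epimorphisms (see \cite{SW06,KS08}). Simon's problem \cite[Problem~1.12]{Kir97} predicts that they should still make a knot simpler, and for volume this is the following question. We write $G_K$ for the group of a knot $K\subset S^3$ and $\Vol(K)$ for the volume of its exterior.

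\begin{question}\label{question}
If $G_K$ surjects onto $G_{K'}$, is $\Vol(K)\geq\Vol(K')$?
\end{question}

Agol--Liu \cite{AL12} bounded $\Vol(K')$ in terms of the presentation length of $G_K$, and used this to prove that $G_K$ surjects onto only finitely many knot groups. Friedl--L\"uck \cite{FL19} applied $\ell^2$-methods to the corresponding question for the genus. Agol--Ren \cite{AR26} proved that volume is monotone under a different relation, ribbon concordance of fibred knots. For epimorphisms we know of no previous general answer beyond the case of non-zero degree.

By a free-by-cyclic group we mean a group $F\rtimes\Z$ with $F$ free of finite rank. These groups have no fundamental class, but the last term of \eqref{eq volumes} makes sense for them. Andrew--Hughes--Kudlinska \cite{AHK24} put forward $\rho^{(2)}$ as one candidate for their volume, and proved that it agrees with the integral torsion, both being zero, when the monodromy grows polynomially. Clay gave an upper bound for $-\rho^{(2)}$ \cite{Cla17}, and proved positivity under a chain flaring condition \cite{Cla21}; see \cite{Rob26} for cases in which that condition fails. We prove that $-\rho^{(2)}$ has the monotonicity one expects of a volume, although there is no degree to work with.

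\begin{thmx}\label{thm main}
Let $\Gamma=F\rtimes\Z$ and $\Gamma'$ be free-by-cyclic groups, and let $f\colon\Gamma\to\Gamma'$ be an epimorphism with $\ker f\leq F$. Then
\[-\rho^{(2)}(\Gamma)\;\geq\;-\rho^{(2)}(\Gamma').\]
More generally, the normalised $\ell^2$-Alexander torsions of the fibration of $\Gamma$ and of the induced fibration of $\Gamma'$ satisfy $\tau_\Gamma(\lambda)\geq\tau_{\Gamma'}(\lambda)$ for all $\lambda>0$.
\end{thmx}

The condition on $\ker f$ holds automatically when $b_1(\Gamma)=b_1(\Gamma')$. It cannot be dropped: the group $F_2\times\Z$ has vanishing $\ell^2$-torsion and surjects onto the figure-eight knot group.

The theorem is deduced from an inequality for Fuglede--Kadison determinants of Fox matrices over free groups (Theorem~\ref{thm fox}). We pass from one free group to the other through a tower of finite graphs, each obtained from the last by a cyclic cover supported near a few widely separated points. Near each of these points a Fox matrix records paths in a tree, so its minors are $0$ or $\pm1$. An integrality argument then shows that the cover cannot lower the determinant. The comparison of partition functions along towers of graph covers is an idea we take from Ruozzi \cite{Ruo12} and Csikv\'ari \cite{Csi17}, and the use of integrality to bound determinants from below goes back to L\"uck \cite{Luc94}.

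Taking $\Gamma'$ to be a $3$-manifold group, Theorem~\ref{thm main} bounds $-\rho^{(2)}(\Gamma)$ from below by a hyperbolic volume. It also gives bounds from above, and here closed manifolds are allowed.

\begin{corx}\label{cor manifolds}
Let $M$ be a compact orientable aspherical $3$-manifold which fibres over the circle with connected fibre $\Sigma$. Let $f\colon\pi_1M\to\Gamma'$ be an epimorphism onto a free-by-cyclic group with $\ker f\leq\pi_1\Sigma$. Then $\Vol(M)\geq-6\pi\,\rho^{(2)}(\Gamma')$.
\end{corx}

For example, every outer automorphism of a free group is induced by an orientation-preserving homeomorphism of a handlebody. The corollary applies to the mapping torus of the boundary of any such homeomorphism, so it bounds the $\ell^2$-torsion of every free-by-cyclic group by hyperbolic volumes.

The next corollary answers Question~\ref{question} for all fibred knots, and adds a rigidity statement.

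\begin{corx}\label{cor knots}
Let $K$ be a fibred knot, let $K'$ be any knot, and let $f\colon G_K\to G_{K'}$ be an epimorphism. Then $\Vol(K)\geq\Vol(K')$. If $K$ and $K'$ are hyperbolic, then equality holds if and only if $f$ is an isomorphism.
\end{corx}

Our proof uses the freeness of the fibre group in an essential way, and we do not answer Question~\ref{question} for non-fibred $K$. We also do not determine the equality case of Theorem~\ref{thm main} in general. Corollary~\ref{cor knots} suggests the following.

\begin{conjecture}
In the setting of Theorem~\ref{thm main}, suppose that $\Gamma$ is hyperbolic and $\rho^{(2)}(\Gamma)=\rho^{(2)}(\Gamma')$. Then $f$ is an isomorphism.
\end{conjecture}

\subsection*{Structure of the paper}
Section~\ref{sec background} collects background and expresses the $\ell^2$-torsion as the growth rate of a sequence of determinants over the fibre. Section~\ref{sec loft} proves the inequality for Fox matrices. Section~\ref{sec proofs} contains the proofs of Theorem~\ref{thm main} and its corollaries.

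\section{Background on free-by-cyclic groups and determinants}\label{sec background}

Our reference for $\ell^2$-invariants is \cite{Luc02}. Let $G$ be a group. For a square matrix $X$ over $\CC G$, let $\tr_G X$ be the sum of the coefficients of the identity in the diagonal entries. This trace extends to matrices over the group von Neumann algebra. The \emph{Fuglede--Kadison determinant} is given by $\log\det_G X=\tr_G\log|X|$, where $|X|=(X^*X)^{1/2}$. It does not change if $G$ is replaced by a larger group.

For a rectangular matrix $A$ over $\CC G$ and a real number $x>0$, put
\[D_G(A,x)=\tr_G\log(I+xAA^*).\]

\begin{lemma}\label{lem submatrix}
We have $D_G(A,x)=D_G(A^*,x)$. If $B$ is a submatrix of $A$, then $D_G(B,x)\leq D_G(A,x)$.
\end{lemma}

\begin{proof}
The operators $AA^*$ and $A^*A$ have the same spectral measure away from zero, which gives the first claim. Deleting columns of $A$ decreases the positive operator $AA^*$, and the logarithm is operator monotone. Rows are handled by passing to $A^*$.
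\end{proof}

Let $T$ be an $n\times n$ matrix over $\CC G$. Its \emph{Brown measure} \cite{Bro86} is the unique compactly supported measure $\mu_T$ on $\CC$, of total mass $n$, such that
\begin{equation}\label{eq brown}
\log{\det}_G(I-wT)=\int\log|1-w\xi|\,d\mu_T(\xi)\qquad\text{for all }w\in\CC.
\end{equation}

\begin{thm}[Haagerup--Schultz]\emph{\cite[Theorem~8.1]{HS09}}\label{thm HS}
As $k\to\infty$, the spectral measures of the operators $|T^k|^{1/k}$ converge weakly to the image of $\mu_T$ under $\xi\mapsto|\xi|$.
\end{thm}

This is stated in \cite{HS09} for $\mathrm{II}_1$ factors, with convergence in the strong operator topology. It applies here because a finite von Neumann algebra embeds in such a factor, preserving the normalised trace.

Now let $F$ be free with basis $S$. Recall that the \emph{Fox derivative} of a word $w$ with respect to $s\in S$ is
\[\frac{\partial w}{\partial s}=\sum_{w=usv}u\;-\sum_{w=us^{-1}v}us^{-1}\;\in\;\Z F,\]
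where the sums run over the occurrences of $s^{\pm1}$ in $w$. It depends only on the element of $F$ that $w$ represents. For $\varphi\in\mathrm{Aut}(F)$, write $J(\varphi)=(\partial\varphi(s)/\partial s')_{s,s'\in S}$. The chain rule gives $J(\varphi^k)=\varphi^{k-1}(J(\varphi))\cdots\varphi(J(\varphi))\,J(\varphi)$.

Let $\Gamma=F\rtimes_\varphi\langle t\rangle$, where $tgt^{-1}=\varphi(g)$, and put $T=t^{-1}J(\varphi)$. The mapping torus of $\varphi$ on the rose gives the formula
\begin{equation}\label{eq torsion}
-\rho^{(2)}(\Gamma)=\log{\det}_\Gamma(I-T);
\end{equation}
see \cite[Section~7.4]{Luc02} or \cite{Cla17}. The left hand side depends only on the group $\Gamma$, and it is multiplied by the index on passing to a subgroup of finite index. The \emph{$\ell^2$-Alexander torsion} \cite{DFL16} of the fibration $\Gamma\to\Z$, normalised to equal $1$ for small $\lambda$, is the function
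\[\tau_\Gamma(\lambda)=\frac{\det_\Gamma(I-\lambda T)}{\max\{1,\lambda\}},\qquad\lambda>0.\]
Thus $\log\tau_\Gamma(1)=-\rho^{(2)}(\Gamma)$.

The next proposition moves the computation from $\Gamma$ to the free group $F$.

\begin{prop}\label{prop growth}
For every $\lambda>0$,
\[\log{\det}_\Gamma(I-\lambda T)=\lim_{k\to\infty}\frac{1}{2k}\,D_F\bigl(J(\varphi^k),\lambda^{2k}\bigr).\]
\end{prop}

\begin{proof}
For $z\in S^1$ there is a trace-preserving $*$-automorphism of $\CC\Gamma$ which fixes $F$ and sends $t$ to $z^{-1}t$. It sends $T$ to $zT$, so $\det_\Gamma(I-z\lambda T)$ is independent of $z$. Average \eqref{eq brown} over the circle $|w|=\lambda$. Jensen's formula and Theorem~\ref{thm HS} give
\[\log{\det}_\Gamma(I-\lambda T)=\int\log^+|\lambda\xi|\,d\mu_T(\xi)=\lim_{k\to\infty}\frac1k\tr_\Gamma\log^+\bigl(\lambda^k|T^k|\bigr).\]
By the chain rule $T^k=t^{-k}J(\varphi^k)$, so $|T^k|=|J(\varphi^k)|$. Finally, $\frac12\log(1+y^2)$ and $\log^+y$ differ by at most $\frac12\log2$ for all $y\geq0$. The resulting error is at most $|S|\log 2/2k$.
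\end{proof}

We also record two standard facts about free groups.

\begin{lemma}[Nielsen]\emph{\cite[Proposition~I.2.12]{LS77}}\label{lem nielsen}
Let $F\to F'$ be an epimorphism of free groups of finite rank. Then $F$ has a basis $S'\sqcup S''$ such that $S'$ maps bijectively to a basis of $F'$ and $S''$ maps to the identity.
\end{lemma}

\begin{lemma}\label{lem kernel}
Let $\Gamma'$ be free-by-cyclic. If an epimorphism $\Gamma'\to\Z$ has finitely generated kernel, then that kernel is free.
\end{lemma}

\begin{proof}
The kernel is finitely presented, because $\Gamma'$ is coherent \cite{FH99}. In a finitely generated group of cohomological dimension at most two, a finitely presented normal subgroup of infinite index is free \cite{Bie76}.
\end{proof}

\section{Loft conversions}\label{sec loft}

The aim of this section is to prove the following theorem.

\begin{thm}\label{thm fox}
Let $F$ be free on the finite set $S'\sqcup S''$, let $F'$ be free on $S'$, and let $\kappa\colon F\to F'$ be the retraction which kills $S''$. Let $w_1,\dots,w_m\in F$, and let $A=(\partial w_i/\partial s)_{1\leq i\leq m,\,s\in S'}$. Then
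\[D_F(A,x)\geq D_{F'}(\kappa(A),x)\qquad\text{for all }x>0.\]
\end{thm}

\begin{remark}
The inequality is false for general matrices over $\Z F$. If $c\in S''$ and $A=1+c$, then $D_F(A,x)=2x+O(x^2)$, whereas $D_{F'}(\kappa(A),x)=4x+O(x^2)$.
\end{remark}

We begin with three lemmas about finite matrices. A matrix is \emph{totally unimodular} if all of its minors lie in $\{0,1,-1\}$. The first lemma is the classical fact that network matrices have this property. It is the only feature of Fox matrices that we will use.

\begin{lemma}\label{lem tree}
Consider finitely many edge paths in a finite tree with oriented edges. The matrix which records the signed number of times that each path crosses each edge is totally unimodular.
\end{lemma}

\begin{proof}
Let $Q$ be a square submatrix. After collapsing the other edges, we may assume that the columns of $Q$ are indexed by all the edges of the tree. Let $N$ be the edge--vertex incidence matrix of the tree with one column deleted, so that $\det N=\pm1$. A row of $QN$ records the boundary of a path. It therefore has at most one entry $1$, at most one entry $-1$, and no other non-zero entries. Such a matrix has determinant in $\{0,\pm1\}$: either every row sums to zero, or we may expand along a row with a single non-zero entry and use induction.
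\end{proof}

\begin{lemma}\label{lem arithmetic}
Let $B(z)$ be a finite matrix over $\Z[z^{\pm1}]$ such that $B(1)$ is totally unimodular. For every prime $p$ and every $x>0$,
\[\frac1p\sum_{\zeta^p=1}\log\det\bigl(I+xB(\zeta)B(\zeta)^*\bigr)\;\geq\;\log\det\bigl(I+xB(1)B(1)^*\bigr).\]
\end{lemma}

\begin{proof}
Let $P_\alpha\in\Z[z^{\pm1}]$ run over the minors of $B(z)$, including the empty minor $1$, and let $r_\alpha$ be the size of $P_\alpha$. By the Cauchy--Binet formula,
\[\det\bigl(I+xB(\zeta)B(\zeta)^*\bigr)=\sum_\alpha x^{r_\alpha}|P_\alpha(\zeta)|^2.\]
The product $\prod_{\zeta^p=1}P_\alpha(\zeta)$ is a rational integer. If $P_\alpha(1)=\pm1$, then this integer is non-zero. Indeed, otherwise $1+z+\dots+z^{p-1}$ would divide $P_\alpha$, and $p$ would divide $P_\alpha(1)$. Since $P_\alpha(1)\in\{0,\pm1\}$, it follows that $\prod_\zeta|P_\alpha(\zeta)|^{2/p}\geq P_\alpha(1)^2$ for every $\alpha$. H\"older's inequality now gives
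\[\prod_{\zeta^p=1}\Bigl(\sum_\alpha x^{r_\alpha}|P_\alpha(\zeta)|^2\Bigr)^{1/p}\geq\sum_\alpha x^{r_\alpha}\prod_{\zeta^p=1}|P_\alpha(\zeta)|^{2/p}\geq\sum_\alpha x^{r_\alpha}P_\alpha(1)^2.\qedhere\]
\end{proof}

\begin{lemma}\label{lem interlace}
Let $X_1$ and $X_2$ be Hermitian matrices with spectra in $[0,a]$, which agree after deleting $r$ rows and the corresponding columns. Then, for every $h\in C^1[0,a]$,
\[|\tr h(X_1)-\tr h(X_2)|\leq r\int_0^a|h'|.\]
\end{lemma}

\begin{proof}
Let $n_i(u)$ be the number of eigenvalues of $X_i$ greater than $u$. By Cauchy interlacing, $n_i(u)$ exceeds the corresponding count for the common submatrix by a number between $0$ and $r$. Hence $|n_1-n_2|\leq r$. The difference of the traces equals $\int_0^a h'(u)\,(n_1(u)-n_2(u))\,du$.
\end{proof}

\subsection*{Killing one generator}
Theorem~\ref{thm fox} follows by applying the next proposition to the elements of $S''$ in turn, with $S_0=S'$. Here we use that killing a generator $c$ sends $\partial w/\partial s$ to the Fox derivative of the image of $w$, for every $s\neq c$.

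\begin{prop}\label{prop one}
Let $F$ be free on a finite set $S$, let $c\in S$, and let $\kappa\colon F\to\bar F$ be the retraction onto the free group on $S\setminus\{c\}$ which kills $c$. Let $S_0\subseteq S\setminus\{c\}$, let $w_1,\dots,w_m\in F$, and let $A=(\partial w_i/\partial s)_{1\leq i\leq m,\,s\in S_0}$. Then $D_F(A,x)\geq D_{\bar F}(\kappa(A),x)$ for all $x>0$.
\end{prop}

We fix these data, together with $x>0$ and $\varepsilon>0$, for the rest of the section. Let $\ell\geq1$ be an upper bound for the lengths of the $w_i$. The absolute values of the coefficients of all the entries of $A$ sum to at most $m\ell$. So, in every unitary representation of $F$, the spectrum of $AA^*$ lies in $[0,a]$, where $a=(m\ell)^2$.

Choose a non-constant real polynomial $q$ such that the function $h(u)=\log(1+xu)-q(u)$ satisfies
\begin{equation}\label{eq approx}
h(0)=0\qquad\text{and}\qquad\int_0^a|h'|\leq\varepsilon.
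\end{equation}
In particular $|h|\leq\varepsilon$ on $[0,a]$. Put $R=2\ell\deg q$ and $L=2(R+\ell)+1$, and fix a prime $p>L$.

Let $\Omega$ be a finite right $F$-set. We identify $\Omega$ with its Schreier graph, which has an edge $(\omega,s)$ from $\omega$ to $\omega s$ for each $\omega\in\Omega$ and $s\in S$. A \emph{$c$-loop} is an edge $(\omega,c)$ with $\omega c=\omega$. Let $\Omega^\circ$ be the graph obtained by deleting the $c$-loops, and let $\theta(\Omega)$ be the proportion of points of $\Omega$ fixed by $c$. We call $\Omega$ \emph{spacious} if $\Omega^\circ$ has no non-trivial reduced closed path of length at most $L$.

Let $A_\Omega$ be the image of $A$ in the permutation representation on $\Omega$. Its row $(\omega,i)$ corresponds to the path which starts at $\omega$ and reads $w_i$. Its entry in the column $(\omega',s)$ is the signed number of times that this path crosses the edge $(\omega',s)$. Define
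\[E(\Omega)=\frac{1}{|\Omega|}\tr q(A_\Omega A_\Omega^*).\]

Call a set $Y$ of fixed points of $c$ \emph{scattered} if distinct points of $Y$ are at distance greater than $L$. The \emph{conversion} of $\Omega$ along $Y$ is the $F$-set $\Omega_Y=\Omega\times\Z/p$ with action
\[(\omega,j)s=\begin{cases}(\omega,j+1)&\text{if $s=c$ and $\omega\in Y$,}\\(\omega s,j)&\text{otherwise,}\end{cases}\qquad s\in S.\]
In other words, we stack $p$ copies of $\Omega$ and replace each $c$-loop at a point of $Y$ by a staircase joining the copies. Observe that
\begin{equation}\label{eq theta}
\theta(\Omega_Y)=\theta(\Omega)-\frac{|Y|}{|\Omega|}.
\end{equation}

\begin{lemma}\label{lem spacious}
If $\Omega$ is spacious and $Y$ is scattered, then $\Omega_Y$ is spacious.
\end{lemma}

\begin{proof}
If not, then $\Omega_Y^\circ$ contains a non-trivial cyclically reduced closed path of length at most $L$. It projects to a cyclically reduced closed path $\gamma$ in $\Omega$, all of whose $c$-loops are based in $Y$. Since $\Omega$ is spacious, $\gamma$ traverses the $c$-loop at some $y\in Y$. It meets no other point of $Y$, as $Y$ is scattered. Hence $\gamma$ is a concatenation of powers of this loop and of reduced closed paths at $y$ in $\Omega^\circ$. The latter paths are trivial, so $\gamma$ reads $c^j$ with $0<|j|\leq L<p$. No lift of such a path to $\Omega_Y$ is closed, a contradiction.
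\end{proof}

The next lemma is the key estimate. Its error term is proportional to the number of loops converted, rather than to the size of $\Omega$.

\begin{lemma}\label{lem step}
If $\Omega$ is spacious and $Y$ is scattered, then
\[E(\Omega_Y)\geq E(\Omega)-\varepsilon m\ell\,\bigl(\theta(\Omega)-\theta(\Omega_Y)\bigr).\]
\end{lemma}

\begin{proof}
For an edge path $\gamma$ in $\Omega$, let $\nu_Y(\gamma)$ be the signed number of times that $\gamma$ traverses a $c$-loop based in $Y$. Define a matrix $A_Y(z)$ over $\Z[z^{\pm1}]$ in the same way as $A_\Omega$, except that each crossing of an edge is given the weight $z^{\nu_Y(\gamma)}$, where $\gamma$ is the part of the path before that crossing. Then $A_Y(1)=A_\Omega$. For $\zeta\in S^1$, the matrix $A_Y(\zeta)$ is the image of $A$ in a unitary representation of $F$. The Fourier transform on $\Z/p$ identifies $A_{\Omega_Y}$ with $\bigoplus_{\zeta^p=1}A_Y(\zeta)$.

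For a finite matrix $B$, abbreviate $\tr q(BB^*)$ to $q[B]$. We have shown that
\begin{equation}\label{eq fourier}
E(\Omega_Y)-E(\Omega)=\frac{1}{|\Omega|}\cdot\frac1p\sum_{\zeta^p=1}\bigl(q[A_Y(\zeta)]-q[A_Y(1)]\bigr).
\end{equation}
For $y\in Y$, let $B_y(z)$ be the submatrix of $A_{\{y\}}(z)$ formed by the rows $(\omega,i)$ with $\omega$ at distance at most $R$ from $y$. We claim that
\begin{equation}\label{eq local}
q[A_Y(\zeta)]-q[A_Y(1)]=\sum_{y\in Y}\bigl(q[B_y(\zeta)]-q[B_y(1)]\bigr).
\end{equation}

To see this, let $1\leq j\leq\deg q$ and expand $\tr(A_Y(\zeta)A_Y(\zeta)^*)^j$ into monomials. A monomial involves a cyclic sequence of $j$ rows and determines a closed path $\gamma$. This path runs along the first row to some edge, runs backwards along the second row from that edge to its starting point, and continues in the same way. It has length at most $2j\ell\leq R$ and passes through the starting points of all $j$ rows. The monomial equals $\pm\zeta^{\nu_Y(\gamma)}$, so it contributes to the left hand side of \eqref{eq local} only if $\gamma$ traverses the $c$-loop at some $y\in Y$. In that case $\gamma$ meets no other point of $Y$, and all $j$ rows are rows of $B_y$. These monomials are therefore exactly those in the expansion for $B_y(\zeta)$ whose path traverses the loop at $y$, and they have the same exponents. This proves \eqref{eq local}.

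Fix $y\in Y$. The paths given by the rows of $B_y$ lie in the ball of radius $R+\ell$ about $y$. Since $\Omega$ is spacious, this ball spans a tree in $\Omega^\circ$. Deleting the $c$-loops from a path leaves an edge path in this tree. It does not change the row of $B_y(1)$, because $c\notin S_0$. By Lemma~\ref{lem tree}, $B_y(1)$ is totally unimodular, and so Lemma~\ref{lem arithmetic} applies to $B_y(z)$.

It remains to pass from the logarithm to $q$. An occurrence of $c^{\pm1}$ in $w_i$ traverses the loop at $y$ for exactly one choice of starting point. Hence $B_y(\zeta)$ and $B_y(1)$ differ in at most $m\ell$ rows. By Lemma~\ref{lem interlace} and \eqref{eq approx},
\[\bigl|\tr h(B_y(\zeta)B_y(\zeta)^*)-\tr h(B_y(1)B_y(1)^*)\bigr|\leq\varepsilon m\ell.\]
As $q(u)=\log(1+xu)-h(u)$, Lemma~\ref{lem arithmetic} yields
\[\frac1p\sum_{\zeta^p=1}\bigl(q[B_y(\zeta)]-q[B_y(1)]\bigr)\geq-\varepsilon m\ell.\]
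Now sum over $y\in Y$, and use \eqref{eq theta}, \eqref{eq fourier} and \eqref{eq local}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop one}]
Write the sum of the diagonal entries of $q(AA^*)$ as $\sum_g\alpha_g\,g$. Only elements of length at most $R$ occur. For every finite $F$-set $\Omega$,
\begin{equation}\label{eq fixed}
E(\Omega)=\sum_g\alpha_g\,\frac{|\{\omega\in\Omega:\omega g=\omega\}|}{|\Omega|}.
\end{equation}

Let $\Omega_0$ be a finite quotient of $\bar F$ in which every non-trivial element of length at most $L$ survives, and let $F$ act on it through $\kappa$. Then $\Omega_0$ is spacious and $\theta(\Omega_0)=1$. By \eqref{eq fixed},
\[E(\Omega_0)=\sum_{\kappa(g)=1}\alpha_g=\tr_{\bar F}q\bigl(\kappa(A)\kappa(A)^*\bigr).\]
Given $\Omega_j$, choose a maximal scattered set $Y_j\subseteq\Omega_j$, and let $\Omega_{j+1}$ be the conversion of $\Omega_j$ along $Y_j$. Every $\Omega_j$ is spacious by Lemma~\ref{lem spacious}. The error terms in Lemma~\ref{lem step} telescope, so
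\begin{equation}\label{eq telescope}
E(\Omega_j)\geq E(\Omega_0)-\varepsilon m\ell\qquad\text{for all }j.
\end{equation}

Let $b$ be the number of elements of $F$ of length at most $L$. By maximality, every fixed point of $c$ in $\Omega_j$ is within distance $L$ of $Y_j$. Hence \eqref{eq theta} gives $\theta(\Omega_{j+1})\leq(1-1/b)\,\theta(\Omega_j)$, and so $\theta(\Omega_j)\to0$.

Suppose that a non-trivial element $g$ of length at most $R$ fixes $\omega\in\Omega_j$. Since $\Omega_j$ is spacious, the reduced closed path reading $g$ from $\omega$ traverses a $c$-loop. So $\omega$ is within distance $R$ of a fixed point of $c$. The proportion of points fixed by $g$ is therefore at most $b\,\theta(\Omega_j)$. It follows from \eqref{eq fixed} that
\[\lim_{j\to\infty}E(\Omega_j)=\alpha_1=\tr_Fq(AA^*).\]

Combining this with \eqref{eq telescope} and the bound $|h|\leq\varepsilon$, we obtain
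\begin{align*}
D_F(A,x)&\geq\tr_Fq(AA^*)-\varepsilon m\\
&\geq\tr_{\bar F}q\bigl(\kappa(A)\kappa(A)^*\bigr)-\varepsilon m(\ell+1)\\
&\geq D_{\bar F}(\kappa(A),x)-\varepsilon m(\ell+2).
\end{align*}
As $\varepsilon$ was arbitrary, this proves the proposition, and with it Theorem~\ref{thm fox}.
\end{proof}

\section{Proof of the main theorem}\label{sec proofs}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Write $\Gamma=F\rtimes_\varphi\langle t\rangle$ and put $F'=f(F)$. Since $\ker f\leq F$, the quotient $\Gamma'/F'$ is infinite cyclic and is generated by the image of $f(t)$. By Lemma~\ref{lem kernel}, $F'$ is free. Thus $\Gamma'=F'\rtimes_{\varphi'}\langle f(t)\rangle$, and $f\varphi=\varphi'f$ on $F$.

Choose a basis $S'\sqcup S''$ of $F$ as in Lemma~\ref{lem nielsen}, and identify $S'$ with its image in $F'$. Then $f|_F$ is the retraction $\kappa$ of Theorem~\ref{thm fox}. Let $A_k$ be the submatrix of $J(\varphi^k)$ whose rows and columns are indexed by $S'$. For $s,s'\in S'$,
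\[\kappa\Bigl(\frac{\partial\varphi^k(s)}{\partial s'}\Bigr)=\frac{\partial\,\kappa\varphi^k(s)}{\partial s'}=\frac{\partial\varphi'^k(s)}{\partial s'},\]
so $\kappa(A_k)=J(\varphi'^k)$. By Lemma~\ref{lem submatrix} and Theorem~\ref{thm fox},
\[D_F\bigl(J(\varphi^k),\lambda^{2k}\bigr)\geq D_F\bigl(A_k,\lambda^{2k}\bigr)\geq D_{F'}\bigl(J(\varphi'^k),\lambda^{2k}\bigr)\]
for all $k\geq1$ and $\lambda>0$. Divide by $2k$ and let $k\to\infty$. Proposition~\ref{prop growth} gives $\tau_\Gamma(\lambda)\geq\tau_{\Gamma'}(\lambda)$. By \eqref{eq torsion}, the case $\lambda=1$ is the inequality for $\rho^{(2)}$.
\end{proof}

\begin{remark}\label{rem betti}
If $b_1(\Gamma)=b_1(\Gamma')$, then any epimorphism $f\colon\Gamma\to\Gamma'$ induces an isomorphism on abelianisations modulo torsion. Every homomorphism $\Gamma\to\Z$ then factors through $f$, so $\ker f\leq F$, as claimed in the introduction.
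\end{remark}

For closed $3$-manifolds we will drill a single curve out of a large cover. The next lemma says that this changes the normalised volume very little. For a manifold with boundary, $\|\cdot\|$ denotes the relative simplicial volume.

\begin{lemma}\label{lem drill}
Let $M$ be a closed oriented $3$-manifold, let $U\subset M$ be a smoothly embedded solid torus, and let $\varepsilon>0$. There is a constant $C$ with the following property. If $M_1\to M$ is a connected cover of finite degree $d$, and $U_1$ is a component of the preimage of $U$ which has degree $e$ over $U$, then
\[\|M_1\setminus\operatorname{int}U_1\|\leq d\,(\|M\|+\varepsilon)+Ce.\]
\end{lemma}

\begin{proof}
Choose a real fundamental cycle $z$ of $M$ with $|z|_1\leq\|M\|+\varepsilon$. Let $z_0$ be the fundamental cycle of a triangulation in which $U$ is a subcomplex, and write $z_0-z=\partial w$. We denote the transfer of a chain to $M_1$ by a tilde. Write $\tilde z_0=y+y_1$, where $y_1$ consists of the simplices in $U_1$. Let $w_1$ be the part of $\tilde w$ consisting of the simplices which meet $U_1$.

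Fix a compact subset $P$ of the universal cover of $M$ which lifts a fundamental domain for $U$. Then $U_1$ is covered by the images of $e$ translates of $P$. For a given singular simplex of $M$, only finitely many of its lifts to the universal cover meet $P$. Hence $|y_1|_1+|\partial w_1|_1\leq Ce$, with $C$ independent of $M_1$ and $U_1$.

The chain $y$ is a relative fundamental cycle of $M_1\setminus\operatorname{int}U_1$, and $\tilde w-w_1$ is supported in this manifold. So
\[y-\partial(\tilde w-w_1)=\tilde z-y_1+\partial w_1\]
is also a relative fundamental cycle. Its norm is at most $d|z|_1+Ce$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor manifolds}]
If $\Sigma$ has boundary, then $\pi_1M$ is free-by-cyclic, and the result follows from Theorem~\ref{thm main} and \eqref{eq volumes}.

Suppose that $\Sigma$ is closed. The group $F'=f(\pi_1\Sigma)$ is free by Lemma~\ref{lem kernel}. We may assume that it is non-trivial, since $\rho^{(2)}(\Z)=0$. Isotope the monodromy to be the identity on a disc containing the basepoint. This disc sweeps out a solid torus $U$, and the basepoint sweeps out a loop $t\in\pi_1M$.

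Given $N\geq1$, choose a subgroup $F_1'\leq F'$ of index $N$, and choose $e\geq1$ such that $f(t)^e$ normalises $F_1'$. The subgroup $\Gamma_1'=F_1'\rtimes\langle f(t)^e\rangle$ has index $Ne$ in $\Gamma'$. Let $M_1$ be the cover of degree $Ne$ corresponding to $f^{-1}(\Gamma_1')$. Let $U_1$ be the component of the preimage of $U$ through the basepoint. It has degree $e$ over $U$, and it meets each fibre of $M_1$ in a single disc.

The manifold $M_1^\circ=M_1\setminus\operatorname{int}U_1$ therefore fibres with a bounded fibre. The composition $\pi_1M_1^\circ\to\pi_1M_1\to\Gamma_1'$ is an epimorphism whose kernel lies in the fibre group. By the first case and Lemma~\ref{lem drill},
\[-6\pi Ne\,\rho^{(2)}(\Gamma')=-6\pi\,\rho^{(2)}(\Gamma_1')\leq v_3\|M_1^\circ\|\leq v_3Ne\,(\|M\|+\varepsilon)+v_3Ce.\]
Divide by $Ne$, let $N\to\infty$, and then let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor knots}]
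The fibre group of $K$ is the commutator subgroup of $G_K$, and it surjects onto the commutator subgroup of $G_{K'}$. The latter is thus finitely generated, so $K'$ is fibred by Stallings' theorem \cite{Sta62}. Both groups are now free-by-cyclic with first Betti number one. The inequality follows from Theorem~\ref{thm main}, Remark~\ref{rem betti} and \eqref{eq volumes}.

Suppose that both knots are hyperbolic. If $f$ is an isomorphism, then the volumes agree by \eqref{eq volumes}. Conversely, assume that $\Vol(K)=\Vol(K')$, and let $l\in G_K$ be the longitude.

We first show that $f(l)\neq1$. Otherwise $f$ factors through the fundamental group of the $0$-surgery $K(0)$. This is the closed surface bundle obtained by capping off the fibres, so Corollary~\ref{cor manifolds} gives $\Vol(K')\leq\Vol(K(0))$. For large $j$, the orbifold obtained by filling along $l$ with cone angle $2\pi/j$ is hyperbolic, and its volume is strictly less than $\Vol(K)$ \cite{Thu78,NZ85}. A $d$-sheeted manifold cover of this orbifold maps to $K(0)$ with degree $d$. Hence $\Vol(K(0))<\Vol(K)$, which is a contradiction.

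The meridian of $K$ maps to a generator of the abelianisation of $G_{K'}$, while $f(l)$ is null-homologous and has infinite order. So $f$ is injective on the peripheral subgroup. Since $K'$ is hyperbolic, the image of this subgroup is peripheral. It follows that $f$ is induced by a map of knot exteriors which restricts to a covering of the boundary tori. We obtain a proper map of the complements of some degree $\delta\neq0$.

The volume rigidity theorem of Gromov and Thurston, in the finite volume form of \cite{BCS05}, states that $\Vol(K)\geq|\delta|\Vol(K')$, with equality only if the map is properly homotopic to a covering. Hence $|\delta|=1$ and $f$ is an isomorphism.
\end{proof}

\end{document}
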